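\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\Jb}{\overline{J}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\sgn}{\operatorname{sgn}}

\numberwithin{equation}{section}

\begin{document}

\title[Counting rational multisections]{Counting rational multisections of elliptic $K3$ surfaces}
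\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic number of rational multisections of each
degree $d\geq 2$ on an elliptic $K3$ surface with $24$ nodal fibers.
In a fixed class modulo the fiber, the number of rational multisections
which are transverse to the singular fibers and have arithmetic genus
at most $h$ is asymptotic to an explicit constant times $h^{12(d-1)}$.
The curves are integral and are counted without multiplicity.

A lower bound is obtained from Noether-Lefschetz theory on Hurwitz space
and the Aspinwall-Morrison formula. An upper bound is obtained from the
Yau-Zaslow formula by localization on moduli spaces of sheaves.
The two bounds agree. As a consequence, almost all of the multisections
are immersed, and the associated covers of $\PP^1$ equidistribute
without escape of mass.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
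\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

\subsection{Rational multisections}
Let $X$ be a nonsingular complex projective $K3$ surface with an
elliptic fibration
$$f:X\rightarrow B=\PP^1$$
of fiber class $F$. We assume throughout that $f$ has $24$ singular
fibers, each an irreducible nodal curve. Let $\Sigma\subset B$ be the
set of critical values. We do not require $f$ to have a section.

A {\em rational multisection} of degree $d>0$ is an integral curve
$C\subset X$ with $C\cdot F=d$ whose normalization $D$ has genus $0$.
It determines a cover
$$g_C: D\rightarrow B$$
of degree $d$. We call $C$ {\em transverse} if $g_C$ is unramified
over $\Sigma$. The arithmetic genus of $C$ is
$$h(C)=1+\tfrac{1}{2}C^2\,.$$

The generic fiber of $f$ is a curve of genus $1$ over $\C(t)$.
Transverse rational multisections are its closed points whose residue
fields have genus $0$ and are unramified at the places of bad reduction.
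Points of degree $1$ are governed by the Mordell-Weil lattice.
For $d\geq 2$, the residue field varies in a family of dimension $2d-2$,
and there is no group law on the set of points.
Since rational curves on $X$ are rigid, each divisor class contains only
finitely many. The problem considered here is to count them, with $h(C)$
in the role of the height.

\subsection{Asymptotics}
Fix a class $\beta\in \Pic(X)$ with $d=\beta\cdot F\geq 2$.
Let $N_\beta(h)$ be the number of transverse rational multisections $C$
satisfying
$$[C]\in \beta+\Z F\,,\qquad h(C)\leq h\,.$$
If $f$ has a section, every degree $d$ occurs, and the first condition
fixes the fiberwise sum of the points of $C$. We will use the notation
$$q=2d-2\,,\qquad w=12(d-1)\,.$$

\begin{Theorem}\label{main}
As $h\rightarrow\infty$,
$$N_\beta(h)\ \sim\ \frac{1}{d^{13}\, w!}
\left(\frac{2\pi h}{d}\right)^{w}.$$
\end{Theorem}

The right side depends only upon $d$. In particular, it does not depend
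upon the Picard rank of $X$. For bisections, the formula reads
$$N_\beta(h)\ \sim\ \frac{\pi^{12}}{2^{13}\cdot 12!}\ h^{12}\,.$$

\subsection{Hurwitz spaces}\label{hur}
Let $\overline{M}_0(B,d)$ be the moduli stack of genus $0$ stable maps
of degree $d$, and let
$$\HH\subset \overline{M}_0(B,d)$$
be the open substack of maps $g:D\rightarrow B$ with nonsingular domain
and $2d-2$ distinct branch points, none in $\Sigma$.
It is nonsingular and irreducible of dimension $q$.
A rational multisection $C$ is {\em simple} if $g_C\in \HH$.
Points of $\HH$ have no nontrivial automorphisms if $d\geq 3$.
If $d=2$, every point has automorphism group $\Z/2\Z$, and integrals over
$\HH$ include the factor $\frac12$.

For $g\in\HH$, consider the nonsingular surface
$$\rho: Y_g=D\times_B X\rightarrow X\,.$$
The kernels of the trace maps $H^{2,0}(Y_g)\rightarrow H^{2,0}(X)$ form
a vector bundle $\FF\rightarrow \HH$ of rank $q$, with the Hermitian
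metric $\int \omega\wedge\overline{\omega}'$. Let $\cc$ be the top Chern
form of the metric.

\begin{Theorem}\label{equi}
The form $d^3\,\cc$ defines a probability measure on $\HH$ with full
support. Among the curves counted by $N_\beta(h)$, as $h\rightarrow\infty$:
\begin{enumerate}
\item[(i)] the proportion which are simple and have unramified
normalization $D\rightarrow X$ tends to $1$,
\item[(ii)] the points $g_C$ equidistribute with respect to $d^3\,\cc$,
for all bounded continuous test functions on $\HH$.
\end{enumerate}
\end{Theorem}

We obtain no error term in Theorem \ref{main}. Nor do we bound the number
of multisections which ramify over $\Sigma$: transversality is needed
for the localization in Section \ref{loc}.

\subsection{Past work}
Elliptic $K3$ surfaces are the borderline case of the counting problem.
On a rational elliptic surface, rational multisections of degree $d\geq2$
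move in families. On a very general elliptic surface over $\PP^1$ with
a section and $p_g\geq 2$, there are none by a theorem of Ulmer \cite{U}.
Bogomolov and Tschinkel \cite{BT} constructed infinitely many rational
multisections on elliptic $K3$ surfaces, with no bound on the degree, in
order to prove the potential density of rational points.
Every complex projective $K3$ surface contains infinitely many rational
curves by \cite{CGL}. To our knowledge, the order of growth of
$N_\beta(h)$ has not been determined before for any $d\geq 2$.

The Yau-Zaslow formula \cite{YZ}, proven for primitive classes in
\cite{Be,BL}, gives a virtual count of rational curves which grows like
$\exp(4\pi\sqrt{h})$. In the classes $\beta+\Z F$, the virtual count
includes reducible and nonreduced curves. Bryan and Leung \cite{BL}
calculated the contribution of a section with nodal fibers attached.
Proposition \ref{fib} below is a sheaf theoretic analogue for
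multisections, and its proof uses Beauville's action of the
Jacobian \cite{Be}.

Noether-Lefschetz numbers were compared with curve counts on $K3$
surfaces by Maulik and Pandharipande \cite{MP}. Greer \cite{Gr1,Gr2}
counted rational curves on elliptic fibrations which lie over lines in the
base, by applying the theory of Kudla and Millson \cite{KM} to the
elliptic surfaces over the lines. Section \ref{nl} applies the same
translation to covers of $B$.

The closest result to ours is the theorem of Tayou and Tholozan \cite{TT},
following \cite{T}, that Noether-Lefschetz points of a variation of
Hodge structure of weight $2$ equidistribute with respect to the top Chern
form. Proposition \ref{lower} is an instance of their principle,
which we prove directly because we need the exact constant. Such results
are local on the base. They do not bound the number of points near the
boundary of $\HH$, and that bound is the main issue here.

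\subsection{Guide to the proof}
The argument has five steps.
\begin{enumerate}
\item[(i)] Simple rational multisections correspond to vectors of type
$(1,1)$ in a variation of Hodge structure over $\HH$ of rank $2w$ and
discriminant $d^{20}$. Counting lattice points gives a lower bound for
$N_\beta(h)$ proportional to $d^{-10}\int_\HH\cc$.
\item[(ii)] The integral $\int_\HH\cc$ is the Aspinwall-Morrison
integral, with value $d^{-3}$.
\item[(iii)] The Yau-Zaslow number of a primitive ample class is a sum
of {\em nonnegative} contributions of the divisors in the linear system.
\item[(iv)] The total contribution of the divisors formed by a transverse
rational multisection and nodal fibers is calculated by torus
localization. With (iii), we obtain an upper bound for a weighted count
of all transverse rational multisections.
\item[(v)] The curves found in (i) already exhaust the bound of (iv).
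Hence all other transverse rational multisections are negligible.
\end{enumerate}
The steps are carried out in Sections \ref{nl}--\ref{end} respectively.
We write $e$ for the compactly supported topological Euler characteristic,
and define $p_k(n)$ by
$$\sum_{n\geq 0}p_k(n)\,z^n=\prod_{m\geq 1}(1-z^m)^{-k}\,.$$

\section{Noether-Lefschetz theory}\label{nl}

\subsection{Lattices}
Let $g\in\HH$. The elliptic surface $Y_g\rightarrow D$ has $24d$ nodal
fibers and no other singular or multiple fibers, so it is simply
connected. Let $F_g$ be the fiber class. By the ramification formula,
$K_{Y_g}=(2d-2)F_g$. Hence
$$b_2(Y_g)=24d-2\,,\qquad p_g(Y_g)=2d-1\,.$$
We have $\rho_*F_g=F$, $\rho^*F=dF_g$, and $\rho_*\rho^*=d$. Let
$$V_g=\ker\big(\rho_*:H^2(Y_g,\Z)\rightarrow H^2(X,\Z)\big)\,.$$
There is an orthogonal decomposition of Hodge structures
\begin{equation}\label{dec}
H^2(Y_g,\Q)=\rho^*H^2(X,\Q)\oplus V_{g,\Q}\,.
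\end{equation}
The lattice $V_g$ has rank $2w$ and Hodge numbers $(q,2w-2q,q)$.
Let $Q$ be the {\em negative} of the intersection form on $V_{g,\R}$.
Then $Q$ is positive definite on real classes of type $(1,1)$.
The lattices $V_g$ form a polarized variation of Hodge structure over
$\HH$ whose $(2,0)$ part is $\FF$. Define
$$V_g(\beta)=\Big\{\,\alpha-\tfrac{1}{d}\rho^*\beta\ \Big|\
\alpha\in H^2(Y_g,\Z),\ \rho_*\alpha=\beta\,\Big\}\subset V_{g,\Q}\,.$$

\begin{Lemma}\label{lat}
The discriminant of $V_g$ has absolute value $d^{20}$. The set
$V_g(\beta)$ is nonempty, and hence is a coset of $V_g$.
\end{Lemma}

\begin{proof}
Choose a closed topological disk $\Delta\subset B\setminus\Sigma$
containing the branch points of $g$. In the exact sequence
$$H_2(X\setminus f^{-1}\Delta,\Z)\rightarrow H_2(X,\Z)\rightarrow
H^2(f^{-1}\Delta,\Z)=\Z\,,$$
the second map is intersection with $F$. Since $B\setminus\Delta$ is
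simply connected, $\rho$ has a section over $X\setminus f^{-1}\Delta$.
Therefore
\begin{equation}\label{onto}
\rho_*:F_g^\perp\rightarrow F^\perp
\end{equation}
is surjective.

The class $F$ is primitive, so there exists $\sigma\in H^2(X,\Z)$ with
$\sigma\cdot F=1$. Then $\rho^*\sigma\cdot F_g=1$, and the lattices
$$\Lambda=F^\perp/\Z F\,,\qquad \Lambda_g=F_g^\perp/\Z F_g$$
are unimodular. The map $\rho^*:\Lambda\rightarrow\Lambda_g$ is adjoint
to the surjection $\rho_*$, so its image is primitive. The image has rank
$20$ and discriminant $\pm d^{20}$. Its orthogonal complement
$\ker(\rho_*:\Lambda_g\rightarrow\Lambda)$ has the same discriminant up
to sign. Since $\rho_*F_g=F$, the kernel is isometric to $V_g$.

Finally, $\beta-\rho_*\rho^*\sigma=\beta-d\sigma$ lies in $F^\perp$.
By \eqref{onto}, $\beta$ is in the image of $\rho_*$.
\end{proof}

\subsection{Sections}

\begin{Proposition}\label{dict}
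Simple rational multisections $C$ with $[C]\in\beta+\Z F$ are in bijection
with isomorphism classes of pairs $(g,v)$, where $g\in\HH$ and
$v\in V_g(\beta)$ is nonzero of type $(1,1)$. Under the bijection,
$g=g_C$ and
\begin{equation}\label{genus}
h(C)=1-d^2+\frac{d}{2}\,Q(v,v)\,.
\end{equation}
\end{Proposition}

\begin{proof}
Fix $g\in\HH$. A section $P\subset Y_g$ has $P^2=-2d$ by adjunction.
If $\rho_*[P]\in\beta+\Z F$, then
$$v=[P]-\tfrac1d\,\rho^*\rho_*[P]$$
lies in $V_g(\beta)$ and has type $(1,1)$. Conversely, for such a vector
$v$, the class $v+\frac1d\rho^*\beta$ is integral of type $(1,1)$ and has
degree $1$ on $F_g$. It is the class of a line bundle. By Riemann-Roch on
the generic fiber and the irreducibility of all fibers, it equals
$[P]$ modulo $\Z F_g$ for a unique section $P$. The two constructions are
inverse to each other. By \eqref{dec},
\begin{equation}\label{square}
(\rho_*[P])^2=d\,Q(v,v)-2d^2\,.
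\end{equation}

The monodromy group of $g$ is transitive and generated by
transpositions, so it is the full symmetric group. Hence $g$ has no
nontrivial factorization, and either $\rho(P)$ is a section of $f$ or
$P\rightarrow\rho(P)$ is birational. In the first case, $P$ is a pull-back
and $v=0$. In the second, $C=\rho(P)$ is a simple rational multisection
with $g_C=g$, and \eqref{square} gives \eqref{genus}. Since $h(C)\geq0$,
we then have $v\neq 0$. The pair $(g,P)$ is recovered up to isomorphism
from the normalization of $C$.
\end{proof}

\subsection{Densities}
Let $U\rightarrow\HH$ be a simply connected analytic chart. Identify the
spaces $V_{g,\R}$ for $g\in U$ with a single space $V_\R$ by parallel
transport. On $V_\R$, and on its nondegenerate subspaces, we use the
Lebesgue measure $dv$ for which an orthogonal basis of vectors of square
$\pm1$ spans a box of volume $1$. The manifold
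$$W=\{(g,v)\in U\times V_\R\ |\ v \text{ has type $(1,1)$ at } g\}$$
has real dimension $2w$. Let $\Psi:W\rightarrow V_\R$ be the projection.

\begin{Proposition}\label{dens}
The push-forward of the measure $|\Psi^*dv|$ under the map
$(g,v)\mapsto(g,y)$, where $y=Q(v,v)$, is
$$\cc\ \otimes\ \frac{\pi^w\,y^{w-1}\,dy}{(w-1)!}\,.$$
In particular, $\cc$ is nonnegative.
\end{Proposition}

\begin{proof}
We use a Gaussian calculation of the kind made for flux vacua in
\cite{AD}. Fix $g\in U$, holomorphic coordinates $x_1,\ldots,x_q$ at $g$,
and a holomorphic frame $\omega_1,\ldots,\omega_q$ of $\FF$ which is
orthonormal at $g$. Let $\theta_{ij}$ be the $(1,1)$ component of the
Gauss-Manin derivative $\nabla_i\omega_j$ at $g$, and let
$$A_{ij}(v)=Q(\theta_{ij},v)\,.$$

The functions $\zeta_j(u)=\int u\wedge\omega_j$ are complex coordinates
on the real points of $V^{2,0}\oplus V^{0,2}$. There,
$Q(u,u)=-2\sum|\zeta_j|^2$, so Lebesgue measure is $2^q\,d^{2q}\zeta$.
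Differentiating the equations $\int v\wedge\omega_j=0$ shows that a tangent
vector $(\dot{x},\dot{v})$ to $W$ satisfies
$$\zeta_j(\dot{v})=\sum_i\dot{x}_i\,A_{ij}(v)\,.$$
Since $d\Psi$ is the identity along the fibers of $W\rightarrow U$, we find
\begin{equation}\label{jac}
|\Psi^*dv|=2^q\,|\det A(v)|^2\ d^{2q}x\ dv^{1,1}
\end{equation}
along the fiber over $g$. The fiber measure is homogeneous of degree $2w$
in $v$. The push-forward is therefore the product of a density on $U$ with
$y^{w-1}dy$. To identify the density, we integrate against $e^{-\pi y}$.
We must prove
\begin{equation}\label{wick}
2^q\ \mathsf{E}\big[\,|\det A|^2\,\big]\ d^{2q}x=\cc\,,
\end{equation}
where $\mathsf{E}$ is the expectation for the probability measure
$e^{-\pi Q(v,v)}dv^{1,1}$.

Let $G_{ij,kl}=Q(\theta_{ij},\overline{\theta}_{kl})$. The covariances are
$$\mathsf{E}\big[A_{ij}\overline{A}_{kl}\big]=\frac{G_{ij,kl}}{2\pi}\,,
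\qquad
\mathsf{E}\big[A_{ij}A_{kl}\big]=\frac{Q(\theta_{ij},\theta_{kl})}{2\pi}\,.$$
By Griffiths transversality, $Q(\nabla_i\omega_j,\omega_l)$ vanishes
identically, and
$$Q(\theta_{ij},\theta_{kl})=Q(\nabla_i\omega_j,\nabla_k\omega_l)
=-Q(\nabla_k\nabla_i\omega_j,\omega_l)$$
is symmetric in $i$ and $k$. Now expand
$$|\det A|^2=\sum_{\sigma,\tau\in S_q}\sgn(\sigma\tau)
\prod_j A_{\sigma(j)j}\prod_l\overline{A}_{\tau(l)l}$$
and apply Wick's formula. Consider a pairing which joins the unconjugated
factors in columns $j$ and $j'$. Its contribution vanishes after summing
over $\sigma$, since exchanging $\sigma(j)$ and $\sigma(j')$ changes only
the sign. The remaining pairings join column $j$ of $A$ to column
$\kappa(j)$ of $\overline{A}$, for a permutation $\kappa$. Hence
$$\mathsf{E}\big[\,|\det A|^2\,\big]=\frac{1}{(2\pi)^q}
\sum_{\sigma,\tau,\kappa\in S_q}\sgn(\sigma\tau\kappa)
\prod_j G_{\sigma(j)j,\,\tau(j)\kappa(j)}\,.$$
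On the other hand, the curvature matrix of $\FF$ at $g$ is
$$\Theta_{jl}=\sum_{i,k}G_{ij,kl}\ dx_i\wedge d\overline{x}_k$$
by Griffiths' formula \cite{G}. Expanding
$\cc=\det\big(\frac{\sqrt{-1}}{2\pi}\Theta\big)$ and using
$$\sqrt{-1}\,dx_i\wedge d\overline{x}_i=2\,d^2x_i$$
yields \eqref{wick}.
\end{proof}

\subsection{Lower bound}
Define a measure on $\HH\times(0,\infty)$ by
\begin{equation}\label{nu}
\nu=\frac{1}{d^{10}}\ \cc\ \otimes\
\Big(\frac{2\pi}{d}\Big)^{w}\frac{u^{w-1}\,du}{(w-1)!}\,.
\end{equation}

\begin{Proposition}\label{lower}
Let $\phi\geq0$ be a continuous function on $\HH\times(0,\infty)$ with
compact support. Then
$$\liminf_{s\rightarrow\infty}\ s^{-w}\sum_C
\phi\Big(g_C,\frac{h(C)}{s}\Big)\ \geq\ \int\phi\,d\nu\,,$$
where the sum is over simple rational multisections with
$[C]\in\beta+\Z F$.
\end{Proposition}

\begin{proof}
By a partition of unity, we may assume $\phi$ is supported over a chart
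$U$ which maps injectively to the coarse space of $\HH$.
Suppose first $d\geq3$. By Proposition \ref{dict}, the sum is over the
points $(g,v)\in W$ with $0\neq v\in V(\beta)$. Let
$$\Phi(g,v)=\phi\big(g,\tfrac{d}{2}Q(v,v)\big)\,.$$
By \eqref{genus}, each summand equals $\Phi(g,v/\sqrt{s})$ up to an error
which tends to $0$ uniformly.

Let $\chi$ be a continuous function on $W$ with compact support in an open
set on which $\Psi$ is a diffeomorphism onto its image. By
Lemma \ref{lat}, $V(\beta)$ is a translate of a lattice of rank $2w$ and
covolume $d^{10}$. The convergence of Riemann sums gives
$$s^{-w}\sum_{(g,v)}(\chi\Phi)\Big(g,\frac{v}{\sqrt{s}}\Big)
\ \longrightarrow\ \frac{1}{d^{10}}\int_W\chi\Phi\ |\Psi^*dv|\,.$$
Only $O(s^w)$ of the points $(g,v/\sqrt{s})$ lie in the support of $\chi$,
so the errors above do not affect the limit. Finite sums of nonnegative
functions $\chi$ can be chosen to increase to the characteristic function
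of the set where $d\Psi$ is invertible. The measure $|\Psi^*dv|$ vanishes
on the complement. Hence the limit inferior is at least
$d^{-10}\int_W\Phi\,|\Psi^*dv|$, which equals $\int\phi\,d\nu$ by
Proposition \ref{dens}.

If $d=2$, the covering involution acts by $-1$ on $V_\R$, so each curve
corresponds to exactly two points of $W$. The resulting factor $\frac12$ is
the one included in integrals over $\HH$.
\end{proof}

\section{The Hodge bundle}\label{hb}

\subsection{Overview}
We calculate here the total mass of $\cc$. Two results from Hodge theory
are used. Let $S$ be a nonsingular projective variety, and let
$S^\circ\subset S$ be the complement of a simple normal crossings divisor.
\begin{enumerate}
\item[(a)] For a polarized variation of Hodge structure on $S^\circ$ with
unipotent local monodromy, the Chern forms of the Hodge bundles are
integrable and represent the Chern classes of the canonical extensions
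to $S$. See \cite[Corollary 5.23]{CKS} and \cite[Section 5]{K2}.
\item[(b)] Let $\YY\rightarrow S$ be a surjective morphism from a
nonsingular projective variety which is smooth of relative dimension $2$
over $S^\circ$, with unipotent local monodromy on $H^2$. Then the direct
image of $\omega_{\YY/S}$ is the canonical extension of the bundle
$H^{2,0}$. See \cite{Ka} and \cite[Theorem 2.6]{K1}.
\end{enumerate}

\subsection{Canonical extension}
Choose a generically finite surjection
$$S\rightarrow\overline{M}_0(B,d)$$
from a nonsingular projective variety for which the preimage $S^\circ$ of
$\HH$ has simple normal crossings complement, and the local monodromy on
$H^2(Y_g)$ is unipotent. To obtain $S$, take a finite cover of the stack
by a variety, pass to a further cover on which $H^2(Y_g,\Z/3\Z)$ is
constant, and resolve singularities. Let
$$p:\DD\rightarrow S\,,\qquad g:\DD\rightarrow B$$
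be the pull-back of the universal stable map. Let $\overline{\FF}$ be the
canonical extension of $\FF$ to $S$.

\begin{Lemma}\label{ext}
We have
$\OO_S\oplus\overline{\FF}\ \cong\ \big(R^1p_*\,g^*\OO_B(-2)\big)^\vee$.
\end{Lemma}

\begin{proof}
The family $\DD$ is smooth over $S^\circ$. Its total space is therefore
analytically locally either nonsingular or given by an equation
$xy=m$, where $m$ is a monomial in local coordinates on $S$. Such
singularities are toric, and hence rational.

Over $S^\circ$, the divisor $g^{-1}(\Sigma)$ is nonsingular. Choose a
resolution $\DD'\rightarrow\DD$, an isomorphism over $S^\circ$, on which
the pull-back of $\Sigma$ has normal crossings support. Let
$$\YY'=\DD'\times_B X\,.$$
At each critical point, $f$ has the local form $(x,y)\mapsto xy$. So the
singularities of $\YY'$ are again of the form $xy=m$, and are Gorenstein
and rational. Choose a resolution $\YY\rightarrow\YY'$ which is an
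isomorphism over $S^\circ$.

Since $\omega_{X/B}=f^*\OO_B(2)$, the dualizing sheaf of $\YY'$ is the
pull-back of $\omega_{\DD'}\otimes g^*\OO_B(2)$. We push $\omega_{\YY/S}$
forward along
$$\YY\rightarrow\YY'\rightarrow\DD'\rightarrow\DD\rightarrow S\,,$$
using the rationality of the singularities in the first and third steps.
The result is
$$p_*\big(\omega_{\DD/S}\otimes g^*\OO_B(2)\big)
=\big(R^1p_*\,g^*\OO_B(-2)\big)^\vee.$$
By (b) and the decomposition \eqref{dec}, the result is also
$\OO_S\oplus\overline{\FF}$.
\end{proof}

\subsection{Total mass}

\begin{Proposition}\label{mass}
We have $\displaystyle\int_\HH\cc=\frac{1}{d^3}$\,.
\end{Proposition}

\begin{proof}
The Euler sequence
$$0\rightarrow\OO_B(-2)\rightarrow\OO_B(-1)^{\oplus2}\rightarrow\OO_B
\rightarrow0$$
yields an exact sequence of vector bundles on $S$,
$$0\rightarrow\OO_S\rightarrow R^1p_*\,g^*\OO_B(-2)\rightarrow
R^1p_*\,g^*\OO_B(-1)^{\oplus2}\rightarrow0\,.$$
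Since $q$ is even, Lemma \ref{ext} implies
$$c_q(\overline{\FF})=c_q\big(R^1p_*\,g^*\OO_B(-1)^{\oplus2}\big)\,.$$
We apply (a) and divide by the degree of $S$ over $\overline{M}_0(B,d)$
to obtain
$$\int_\HH\cc=\int_{\overline{M}_0(B,d)}
c_q\big(R^1p_*\,g^*\OO_B(-1)^{\oplus2}\big)\,.$$
The right side equals $d^{-3}$ by the Aspinwall-Morrison formula
\cite{AM,Ma,Vo}.
\end{proof}

The form $\cc$ is real analytic, nonnegative, and nonzero on the connected
space $\HH$. So $d^3\,\cc$ is a probability measure with full support, as
claimed in Theorem \ref{equi}.

\section{Sheaves: Positivity}\label{pos}

\subsection{Local contributions}
Let $\gamma\in\Pic(X)$ be a nonzero effective class. Let $M_\gamma$ be the
moduli space of stable sheaves $E$ of pure dimension $1$ with
$$c_1(E)=\gamma\,,\qquad\chi(E)=1\,.$$
For every polarization, stability and semistability are both equivalent
to the condition
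\begin{equation}\label{stab}
\chi(E')\leq0\quad\text{for all subsheaves }E'\subsetneq E\,.
\end{equation}
The space $M_\gamma$ is projective. Taking Fitting supports defines a
morphism $M_\gamma\rightarrow|\gamma|$. For $Z\in|\gamma|$, let
$\epsilon(Z)$ be the Euler characteristic of the fiber over $Z$.

The fiber over an integral curve $C$ is the compactified Jacobian $\Jb C$.
We will use the following facts about curves on $K3$ surfaces.
\begin{enumerate}
\item[(c)] If $C$ is not rational, then $e(\Jb C)=0$, see \cite{Be}.
\item[(d)] If $C$ is rational, then $e(\Jb C)$ is the length of the moduli
space of genus $0$ stable maps to the surface at the normalization of $C$,
see \cite{FGS}. So $e(\Jb C)\geq1$. If the normalization is ramified, the
torsion in its normal sheaf gives a nonzero tangent vector, and
$e(\Jb C)\geq2$.
\item[(e)] If all curves of a complete linear system of arithmetic genus
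$h\geq2$ are integral, the sum of $e(\Jb C)$ over the rational members is
$p_{24}(h)$. This is the Yau-Zaslow formula \cite{Be,YZ}.
\end{enumerate}

\subsection{Specialization}

\begin{Proposition}\label{yz}
Let $\gamma$ be primitive and ample with $\gamma^2=2h-2$. The function
$\epsilon$ on $|\gamma|$ is nonnegative. It is supported on finitely many
divisors, all of whose components are rational, and
$$\sum_{Z\in|\gamma|}\epsilon(Z)=p_{24}(h)\,.$$
\end{Proposition}

\begin{proof}
Choose a family of polarized $K3$ surfaces $(X_t,\gamma_t)$ over a
nonsingular connected pointed curve $(T,0)$, with special fiber
$(X,\gamma)$ and with some fiber of Picard rank $1$. The linear systems
$|\gamma_t|$ form a projective bundle $\mathcal{P}\rightarrow T$. After
shrinking $T$, all curves in $|\gamma_t|$ are integral for $t\neq0$.

The relative moduli space of stable sheaves $\mathcal{M}\rightarrow T$ is
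projective. It is also smooth over $T$: the trace identifies the
obstruction to deforming a stable sheaf with the obstruction to deforming
its determinant, which vanishes \cite{HL,Mu}. Extend $\epsilon$ to
$\mathcal{P}$ as the push-forward of the constructible function $1$ on
$\mathcal{M}$. By (c)--(e), the restriction of $\epsilon$ to $|\gamma_t|$
for $t\neq0$ is nonnegative, is supported on the finite set of rational
curves, and has sum $p_{24}(h)$.

Specialization of constructible functions commutes with proper
push-forward \cite{Ve}. By smoothness, the function $1$ on $\mathcal{M}$
specializes to $1$. Therefore, for $Z\in|\gamma|$,
$$\epsilon(Z)=\sum_{C\in\,\mathsf{B}\cap|\gamma_t|}\epsilon(C)\,,$$
where $\mathsf{B}\subset\mathcal{P}$ is a small ball about $Z$ and
$t\neq0$ is sufficiently near $0$. Every component of a limit of rational
curves is rational. All the claims follow.
\end{proof}

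\section{Sheaves: Localization}\label{loc}

\subsection{Overview}
Let $\mathsf{N}_n\subset|nF|$ be the finite set of divisors supported on
the nodal fibers. We prove here the following factorization.

\begin{Proposition}\label{fib}
There is a series $\mathsf{U}(z)=\sum_{n\geq0}\mathsf{u}(n)z^n$ such that
$$\sum_{n\geq0}\ \sum_{Z\in\mathsf{N}_n}\epsilon(C+Z)\,z^n
=e(\Jb C)\cdot\mathsf{U}(z)^d$$
for every transverse rational multisection $C$ of every degree $d\geq1$.
Moreover, $\mathsf{u}(n)=p_{24}(n)$ for $n\geq3$.
\end{Proposition}

Two torus actions are used. The first separates the branches of $C$. The
second distributes the vertical part of a sheaf among the branches.

\subsection{Extensions}
Let $\cA$ be the category of coherent sheaves $A$ on $X$ which are
supported set-theoretically on $f^{-1}(\Sigma)$ and satisfy
$\chi(A')\leq0$ for all subsheaves $A'\subset A$. Nonzero objects of $\cA$
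are pure of dimension $1$. The objects with fixed $c_1$ and $\chi$ form a
bounded family.

Let $L$ be a torsion free sheaf of rank $1$ on $C$, viewed as a sheaf on
$X$, and let $L^D=\mathcal{E}xt^1(L,\OO_X)$. For $A\in\cA$, the supports of
$L$ and $A$ have no common component. So $\Hom(L,A)$ and
$\Ext^2(L,A)=\Hom(A,L)^\vee$ vanish. Since $L$ has a locally free
resolution of length $1$, we have
\begin{equation}\label{functor}
\Ext^1(L,A)=H^0(L^D\otimes A)\,,
\end{equation}
functorially in $A$. The functor \eqref{functor} depends only upon the
completion of $L$ along the finite set $C\cap f^{-1}(\Sigma)$.

A class $\xi\in\Ext^1(L,A)$ is {\em generating} if $\varphi_*\xi\neq0$ for
every nonzero map $\varphi:A\rightarrow A'$ with $A'\in\cA$.

Let $E$ be a pure sheaf with support cycle $C+Z$, where
$Z\in\mathsf{N}_n$. There is a canonical exact sequence
\begin{equation}\label{ale}
0\rightarrow A\rightarrow E\rightarrow L\rightarrow0\,,
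\end{equation}
where $A$ is the maximal subsheaf supported on fibers and $L$ is torsion
free of rank $1$ on $C$.

\begin{Lemma}\label{gen}
Suppose $\chi(E)=1$. Then $E$ is stable if and only if $A\in\cA$ and the
class $\xi$ of \eqref{ale} is generating.
\end{Lemma}

\begin{proof}
For a subsheaf $E'\subset E$, either $E'\subset A$ or $E/E'$ is supported
on fibers. Hence \eqref{stab} holds if and only if $A\in\cA$ and every
nonzero quotient of $E$ supported on fibers has $\chi>0$.

A nonzero such quotient with $\chi\leq0$ has its last Harder-Narasimhan
factor in $\cA$. Conversely, the image of a nonzero map from $E$ to an
object of $\cA$ is such a quotient. So the condition on quotients is the
vanishing of $\Hom(E,A')$ for all $A'\in\cA$. Since $\Hom(L,A')=0$, the
space $\Hom(E,A')$ is the kernel of
$$\Hom(A,A')\rightarrow\Ext^1(L,A')\,,\qquad
\varphi\mapsto\varphi_*\xi\,.\qedhere$$
\end{proof}

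Let $R_n(L)$ be the moduli of pairs $(A,\xi)$ with $A\in\cA$,
$c_1(A)=nF$, and $\xi$ generating. The Euler characteristic $\chi(A)$ is
not fixed. By \eqref{functor}, $R_n(L)$ is unchanged when $L$ is tensored
by a line bundle on $C$ of any degree. For each value of $\chi(A)$, we may
therefore assume $\chi(L)+\chi(A)=1$. Lemma \ref{gen} then shows that the
generating condition is open and, by the boundedness of stable sheaves,
that only finitely many values of $\chi(A)$ occur. If an automorphism
$\varphi$ of $A$ fixes $\xi$, then $(\varphi-1)_*\xi=0$, so $\varphi=1$.
Hence $R_n(L)$ is an algebraic space of finite type.

After stratification, $E\mapsto L$ defines morphisms to the compactified
Jacobians of $C$ of the various degrees. We identify all of these with
$\Jb C$ by means of a line bundle of degree $1$. The automorphisms of $L$
are scalars, so the fiber over $L$ is $R_n(L)$. We conclude
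\begin{equation}\label{fub}
\sum_{Z\in\mathsf{N}_n}\epsilon(C+Z)=\int_{\Jb C}e\big(R_n(L)\big)\,de\,,
\end{equation}
where the integral is with respect to the Euler characteristic.

\subsection{Formal sections}
Let $\widehat{B}$ be the completion of $B$ along $\Sigma$, and let
$\widehat{X}$ be the completion of $X$ along $f^{-1}(\Sigma)$. Sections
$\sigma$ of $\widehat{X}\rightarrow\widehat{B}$ exist, and each lies in the
smooth locus of $f$. Define $R_n(\sigma)$ as above, using the functor
$$A\mapsto H^0(\OO_\sigma\otimes A)$$
in place of \eqref{functor}.

Let $X_0\rightarrow B$ be the Jacobian fibration of $f$, with zero section
$O$. It is a $K3$ surface with nodal fibers over $\Sigma$, see
\cite[Chapter 11]{H}. The choice of $\sigma$ identifies $\widehat{X}$ with
$\widehat{X}_0$ and takes $\sigma$ to $O$. Hence
$R_n(\sigma)\cong R_n(\OO_O)$, and
$$\mathsf{u}(n)=e\big(R_n(\sigma)\big)$$
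is independent of $\sigma$.

\begin{Lemma}\label{un}
We have $\mathsf{u}(n)=p_{24}(n)$ for $n\geq3$.
\end{Lemma}

\begin{proof}
On $X_0$, the class $O+nF$ is primitive and ample of arithmetic genus $n$,
and $|O+nF|=O+|nF|$. Divisors containing a nonsingular fiber do not
contribute in Proposition \ref{yz}, so
$$\sum_{Z\in\mathsf{N}_n}\epsilon(O+Z)=p_{24}(n)\,.$$
By \eqref{fub} for the curve $O$, the left side is $\mathsf{u}(n)$.
\end{proof}

\subsection{Proof of Proposition \ref{fib}}
Since $C$ is rational, its generalized Jacobian $JC$ is an affine group.
Let $T_C\subset JC$ be the maximal torus. The integrand of \eqref{fub} is
invariant under $T_C$, so the integral may be taken over the $T_C$-fixed
locus. The fixed locus has Euler characteristic $e(\Jb C)$. Therefore, we
need only prove
\begin{equation}\label{goal}
\sum_{n\geq0}e\big(R_n(L)\big)\,z^n=\mathsf{U}(z)^d
\end{equation}
for every $T_C$-fixed sheaf $L$.

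The sheaf $L$ is pushed forward from the partial normalization
$$C'=\Spec\,\mathcal{E}nd(L)\rightarrow C\,.$$
By \cite[Lemma 2.1]{Be}, the stabilizer of $L$ is the kernel of the
surjection $JC\rightarrow JC'$. Since $T_C$ fixes $L$, the group $JC'$ is
unipotent, and every point of $C'$ is unibranch. As $D\rightarrow B$ is
\'etale over $\Sigma$, the curve $C'$ coincides with $D$ near the fibers
over $\Sigma$. The completion of $L$ is therefore
$$\widehat{L}\cong\OO_{\sigma_1}\oplus\cdots\oplus\OO_{\sigma_d}$$
for formal sections $\sigma_1,\ldots,\sigma_d$. By \eqref{functor},
$$\Ext^1(L,A)=\bigoplus_{i=1}^dH^0(\OO_{\sigma_i}\otimes A)\,.$$
Write $\xi=(\xi_1,\ldots,\xi_d)$ accordingly. The torus $T=(\C^*)^d$ acts
on $R_n(L)$ by scaling the components $\xi_i$.

Let $(A,\xi)$ be a $T$-fixed point. For each $t\in T$, there is a unique
$a(t)\in\Aut(A)$ with $a(t)_*\xi_i=t_i\xi_i$ for all $i$. The pairs
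$(t,a(t))$ form a closed subgroup of $T\times\Aut(A)$, so $a$ is an
algebraic action of $T$ on $A$. Let $A_i\subset A$ be the summand of weight
$t_i$. Then $\xi_i\in H^0(\OO_{\sigma_i}\otimes A_i)$. The projection of
$A$ to any other weight summand kills $\xi$, so the other summands vanish,
and
$$A=A_1\oplus\cdots\oplus A_d\,.$$
A map $\varphi=(\varphi_1,\ldots,\varphi_d)$ from $A$ takes $\xi$ to
$(\varphi_{1*}\xi_1,\ldots,\varphi_{d*}\xi_d)$. So $\xi$ is generating if
and only if each $\xi_i$ is generating for $A_i$. Direct sum thus defines a
bijective morphism
$$\coprod_{n_1+\cdots+n_d=n}R_{n_1}(\sigma_1)\times\cdots\times
R_{n_d}(\sigma_d)\ \longrightarrow\ R_n(L)^T\,.$$
Taking Euler characteristics proves \eqref{goal}. The claim about
$\mathsf{u}(n)$ is Lemma \ref{un}. \qed

\section{Theorems \ref{main} and \ref{equi}}\label{end}

\subsection{Upper bound}
Let $\mathcal{C}_\beta$ be the set of transverse rational multisections
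with class in $\beta+\Z F$. For $s>0$, define a measure on $[0,\infty)$ by
$$\mu_s=s^{-w}\sum_{C\in\mathcal{C}_\beta}e(\Jb C)\ \delta_{h(C)/s}\,.$$

Since the fibers of $f$ are irreducible, $\beta+bF$ is ample for large $b$.
A prime dividing $\beta+bF$ must divide $d$. As $F$ is primitive, such a
prime $\ell$ divides $\beta+bF$ for at most one residue of $b$ modulo
$\ell$. Hence $\beta+bF$ is primitive for all $b$ in some residue class
modulo $d$. Let $\mathcal{S}$ be the set of square roots of the arithmetic
genera of these classes, for $b$ large. The ratio of consecutive elements of
$\mathcal{S}$ tends to $1$.

\begin{Proposition}\label{upper}
For every $a>0$,
$$\limsup_{s\in\mathcal{S},\ s\rightarrow\infty}\
\int_{[0,a]}e^{-2\pi u}\,d\mu_s\ \leq\ d^{-w-13}\,.$$
\end{Proposition}

\begin{proof}
Let $\gamma=\beta+bF$ be primitive and ample of arithmetic genus $s^2$.
For $C\in\mathcal{C}_\beta$, we have
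$$\gamma=[C]+n_CF\,,\qquad n_C=\frac{s^2-h(C)}{d}\,.$$
Let $\mathsf{u}_d(n)$ be the coefficient of $z^n$ in $\mathsf{U}(z)^d$.
Distinct curves $C$ give distinct divisors $C+Z$. For $s\geq a$,
Propositions \ref{yz} and \ref{fib} therefore yield
\begin{equation}\label{ineq}
\sum_{h(C)\leq as}e(\Jb C)\ \mathsf{u}_d(n_C)\ \leq\ p_{24}(s^2)\,.
\end{equation}

We use the classical asymptotic formula \cite{Me},
$$p_{24k}(n)\ \sim\ \frac{1}{\sqrt2}\ k^{\,6k+\frac14}\ n^{-6k-\frac34}\,
\exp\big(4\pi\sqrt{kn}\,\big)\,.$$
The series $\mathsf{U}(z)$ differs from $\prod(1-z^m)^{-24}$ by a
polynomial, so
$$\mathsf{u}_d(n)=p_{24d}(n)+O\big(p_{24(d-1)}(n)\big)\ \sim\ p_{24d}(n)\,.$$
Let $u=h(C)/s\in[0,a]$. Then $\sqrt{dn_C}=s-\frac{u}{2}+O(s^{-1})$, and
\begin{align*}
\mathsf{u}_d(n_C)&\sim\frac{1}{\sqrt2}\ d^{\,12d+1}\,s^{-12d-\frac32}\,
e^{4\pi s-2\pi u}\,,\\
p_{24}(s^2)&\sim\frac{1}{\sqrt2}\ s^{-12-\frac32}\,e^{4\pi s}\,,
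\end{align*}
uniformly in $u$. Since $12d+1=w+13$, the ratio is asymptotic to
$$d^{\,w+13}\,s^{-w}\,e^{-2\pi u}\,.$$
Dividing \eqref{ineq} by $p_{24}(s^2)$ completes the proof.
\end{proof}

\subsection{Comparison of the bounds}
Let $\mu$ be the push-forward to $[0,\infty)$ of the measure $\nu$ of
\eqref{nu}. By Proposition \ref{mass},
$$\mu=\frac{1}{d^{13}}\Big(\frac{2\pi}{d}\Big)^w
\frac{u^{w-1}\,du}{(w-1)!}\,.$$
Hence
\begin{equation}\label{match}
\int_0^\infty e^{-2\pi u}\,d\mu=d^{-w-13}\,,
\end{equation}
which is exactly the bound of Proposition \ref{upper}.

Since $e(\Jb C)\geq1$, Proposition \ref{lower} implies
$$\liminf_{s\rightarrow\infty}\int_Ke^{-2\pi u}\,d\mu_s\ \geq\
\int_Ke^{-2\pi u}\,d\mu$$
for every open set $K\subset(0,\infty)$. Let $I\subset[0,1]$ be a closed
interval, and take $K=(0,a)\setminus I$ for $a>1$. We subtract the last
inequality from that of Proposition \ref{upper}, use \eqref{match}, and let
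$a\rightarrow\infty$. The result is
$$\limsup_{s\in\mathcal{S},\ s\rightarrow\infty}\
\int_Ie^{-2\pi u}\,d\mu_s\ \leq\ \int_Ie^{-2\pi u}\,d\mu\,.$$
Dividing $[0,1]$ into arbitrarily short intervals, we find
$$\limsup_{s\in\mathcal{S},\ s\rightarrow\infty}\mu_s([0,1])\ \leq\
\mu([0,1])\,.$$
Let
$$\kappa_d=\mu([0,1])=\frac{1}{d^{13}\,w!}\Big(\frac{2\pi}{d}\Big)^w\,,
\qquad
\widetilde{N}_\beta(s)=\sum_{C\in\mathcal{C}_\beta,\ h(C)\leq s}e(\Jb C)\,.$$
The function $\widetilde{N}_\beta(s)=s^w\mu_s([0,1])$ is nondecreasing, and
the ratio of consecutive elements of $\mathcal{S}$ tends to $1$. So, with
no restriction on $s$,
\begin{equation}\label{sup}
\limsup_{s\rightarrow\infty}\ s^{-w}\,\widetilde{N}_\beta(s)\ \leq\ \kappa_d\,.
\end{equation}

\subsection{Proof of Theorem \ref{main}}
Let $N^\circ_\beta(s)$ be the number of simple curves counted by
$N_\beta(s)$. We have
$$N^\circ_\beta(s)\ \leq\ N_\beta(s)\ \leq\ \widetilde{N}_\beta(s)\,.$$
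Apply Proposition \ref{lower} to functions increasing to the characteristic
function of $\HH\times(0,1)$. We obtain
$$\liminf_{s\rightarrow\infty}\ s^{-w}N^\circ_\beta(s)\ \geq\ \kappa_d\,.$$
By \eqref{sup}, all three counts are asymptotic to $\kappa_d\,s^w$. \qed

\subsection{Proof of Theorem \ref{equi}}
The first claim was proven in Section \ref{hb}. Since
$N^\circ_\beta\sim N_\beta$, almost all of the curves are simple. By (d) of
Section \ref{pos}, the number with ramified normalization is at most
$\widetilde{N}_\beta(s)-N_\beta(s)$, which is $o(s^w)$. We conclude (i).

Consider the measures on $\HH$,
$$m_s=\frac{1}{N_\beta(s)}\sum_C\delta_{g_C}\,,$$
where the sum is over the curves counted by $N^\circ_\beta(s)$. By
Proposition \ref{lower} and Theorem \ref{main},
$$\liminf_{s\rightarrow\infty}\int\psi\,dm_s\ \geq\ d^3\int_\HH\psi\,\cc$$
for every continuous $\psi\geq0$ with compact support, and hence for every
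bounded continuous $\psi\geq0$. If $0\leq\psi\leq1$, we apply the inequality
to both $\psi$ and $1-\psi$. Since $m_s$ has mass at most $1$ and $d^3\,\cc$
has mass $1$, the integral $\int\psi\,dm_s$ converges to
$d^3\int_\HH\psi\,\cc$. We conclude (ii). \qed

\end{document}
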